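\documentclass[reqno,10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\usepackage[colorlinks]{hyperref}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\CP}{\mathbb{CP}}
\newcommand{\RP}{\mathbb{RP}}
\newcommand{\vv}{\mathrm v}
\newcommand{\hh}{\mathrm h}
\newcommand{\I}{\mathsf I}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defi}[thm]{Definition}
\newtheorem{exe}[thm]{Example}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\title[Finsler spheres of constant flag curvature]{On the classification and examples\\ of Finsler spheres of constant flag curvature}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
A compact Finsler manifold of constant flag curvature $K\le 0$ is Riemannian or locally Minkowskian. For $K=1$ there are other examples, but those known in dimension $n\geq 3$ depend on finitely many parameters.

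We obtain two results, valid in every dimension. First, we classify the simply connected manifolds with $K=1$ whose geodesics all close at length $2\pi$. They correspond one-to-one to certain totally real submanifolds $\Sigma$ of the complex quadric $z\cdot z=1$, taken modulo $O(n+1,\C)$. The geodesics are loops in $\Sigma$ which contain only the Fourier modes $-1,1,3,5,\dots$ Second, we show that the condition on $\Sigma$ is open. Hence every small odd vector field on $S^n$ determines a smooth, strongly convex metric with $K=1$, and the moduli space of these metrics is infinite-dimensional. It contains metrics which have no Killing field and are not projectively flat.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Most examples of Finsler metrics come from formulas. One combines a few Riemannian metrics and one-forms by means of a homogeneous function, and then decides in which directions the result is strongly convex. Javaloyes and S\'anchez \cite{JS} did this in great generality. They distinguished the {\em standard} metrics, which are strongly convex on the whole tangent bundle, from the {\em conic} ones, which are defined only on an open cone of directions.

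This distinction is decisive for the basic models of the theory, the metrics of constant flag curvature $K$. Conic metrics with $K=1$ are plentiful. Bryant \cite{Br02} showed that, in dimension $n\geq 3$, the analytic ones depend locally on $n(n-1)$ functions of $n$ variables. Standard metrics on compact manifolds are much more constrained. If $K\le 0$, they are Riemannian or locally Minkowskian \cite{AZ}. If $K=1$ and the metric is reversible, it is Riemannian \cite{Br06,KM}.

So the problem of the compact space forms is to describe the non-reversible metrics with $K=1$. On surfaces much is known, and there are infinite-dimensional families \cite{Br02,BFIMZ,LM}. For $n\geq 3$, the examples known to us are the Randers metrics \cite{BRS}, the projectively flat metrics of \cite{Br97,Br02,Sh03}, and their Zermelo deformations by Killing fields \cite{FM}. All of them are given by formulas with finitely many parameters.

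Our first aim is to classify, in all dimensions, the simply connected manifolds with $K=1$ whose geodesics all close at length $2\pi$. We call them {\em Zoll space forms}. Our second aim is to show that each of them can be deformed, within this class, in a way which depends on $n$ arbitrary functions of $n$ variables. Both results are collected in Theorem \ref{main}.

The underlying idea is simple. The round sphere $S^n$ lies in the complex quadric $Q=\{z\in\C^{n+1}:z\cdot z=1\}$, and its unit speed geodesics contain only the Fourier modes $\pm1$. Move $S^n$ inside $Q$ to a submanifold $\Sigma=-\Sigma$, and allow the modes $-1,1,3,5,\dots$ The velocities of the resulting loops form the indicatrices of a Finsler metric on $\Sigma$ with $K=1$. Conversely, every Zoll space form is obtained from such loops on an essentially unique $\Sigma\subset Q$.

In Section \ref{s2} we introduce the metrics defined by these loops, which we call {\em polar}. We compute their curvature (Theorem \ref{curv}) and prove that they persist under deformations of $\Sigma$ (Theorem \ref{open}). Both proofs rest on one holomorphic frame along each loop.

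In Section \ref{s3} we start from an arbitrary Zoll space form $M$, not necessarily analytic or close to the round sphere. We make $TM$ into a complex manifold, compactify it by adding the space of geodesics, and prove that it is $Q$ (Theorem \ref{quadric}). The zero section then turns out to be smooth in $Q$, and to determine the metric.

In Section \ref{s4} we state the classification and draw consequences. Bryant's metrics correspond to the linear deformations of $S^n$ (Example \ref{exBryant}). Other deformations give families, of any dimension, of metrics with no continuous symmetry which are not projectively flat (Corollary \ref{many}).

Several ideas are borrowed. The use of holomorphic discs with boundary on a totally real submanifold, and of a rough Newlander--Nirenberg theorem to recover that submanifold, is due to LeBrun and Mason \cite{LeM02,LeM07,LeM10}. For $n=2$ our results are closely related to theirs through the dualities of \cite{Br02,LM}. For $n=3$ the unparametrized curves that we obtain are those of \cite{LeM07}. The K\"ahler structure on the space of geodesics is Bryant's \cite{Br02}, and the role of quadrics in the projectively flat case appears in \cite{Br02,Me}. The complex structure on $TM$ is the adapted one of \cite{GS,LS}; see \cite{DK} for its Finsler version and \cite{BL} for its compactification in the Riemannian Zoll case. To our knowledge, the classification and the infinite-dimensional families are new for every $n\geq3$.

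We do not classify the metrics with $K=1$ whose geodesics fail to close at length $2\pi$, such as Katok's. See Remark \ref{limits}.

\section{Polar Finsler metrics}\label{s2}

\subsection{Classical notions}
Manifolds are connected and have dimension $n\geq 2$. Finsler metrics are smooth and standard in the sense of \cite[Def.~3.1]{JS}, and need not be reversible. We recall some facts from \cite{BCS,Sh01}.

Let $g$ be the fundamental tensor of $F$ and $p:SM\to M$ the unit tangent bundle. We write $\gamma_v$ for the geodesic with initial velocity $v$, $\phi_t$ for the geodesic flow and $X$ for its generator. The Hilbert form $\omega_v=g_v(v,dp\,\cdot)$ is a contact form on $SM$, and $X$ is its Reeb field.

The space $v^\perp=\{e:g_v(v,e)=0\}$ is the tangent space of the indicatrix at $v$. The horizontal and vertical lifts $e^\hh$, $e^\vv$ of the vectors $e\in v^\perp$ span $\ker\omega_v$, and
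\begin{equation}\label{domega}
d\omega(e^\vv,f^\hh)=g_v(e,f),\qquad d\omega(e^\vv,f^\vv)=d\omega(e^\hh,f^\hh)=0 .
\end{equation}
The vector $e^\hh+f^\vv$ corresponds to the normal Jacobi field with $J(0)=e$ and $J'(0)=f$, and $d\phi_t$ sends it to $J(t)^\hh+J'(t)^\vv$. Here the prime is the covariant derivative along $\gamma_v$, which preserves $g_{\dot\gamma_v}$. Normal Jacobi fields satisfy $J''+RJ=0$, and $K=1$ means that $R$ is the identity on $\dot\gamma_v^\perp$.

\begin{defi}
A {\em space form} is here a compact, simply connected Finsler manifold with constant flag curvature $K=1$. It is {\em Zoll} if $\phi_{2\pi}$ is the identity.
\end{defi}

The next lemma is well known (see \cite{Sh96,Br02}).

\begin{lemma}\label{alpha}
A space form has an isometry $\alpha$ such that $\phi_\pi=d\alpha$, and every $\gamma_v$ is injective on $[0,\pi]$. In the Zoll case, $\phi_t$ is a free action of $\R/2\pi\Z$.
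\end{lemma}

\begin{proof}
The normal Jacobi fields vanishing at $0$ vanish at $\pi$. So $p\circ\phi_\pi=\alpha\circ p$ for a smooth map $\alpha$, and differentiation along $X$ gives $\phi_\pi=d\alpha$.

The map $\exp_x$ induces a map to $M$ from the closed ball of radius $\pi$ with its boundary collapsed to a point. This map is a local homeomorphism. In the interior there are no conjugate points, and near the collapsed point one uses $\gamma_v(\pi-s)=\gamma_{d\alpha(v)}(-s)$. So it is a covering, and hence a homeomorphism. In particular, no orbit of $\phi_t$ has period $\le\pi$, which gives the last assertion.
\end{proof}

\subsection{Notion}
Put $z\cdot w=\sum_{j=0}^nz_jw_j$ on $\C^{n+1}$, and let
\[
Q=\{z\in\C^{n+1}:z\cdot z=1\}.
\]
The group $O(n+1,\C)$ acts on $Q$. We denote the open unit disc by $\Delta$, and identify $t\in\R/2\pi\Z$ with $\zeta=e^{it}\in\partial\Delta$.

\begin{defi}\label{dpolar}
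\begin{enumerate}[(i)]
\item A smooth loop $c$ in $\C^{n+1}$ is {\em polar} if it has the form
\[
c(t)=\sum_{k\geq0}a_ke^{i(2k-1)t}.
\]
Equivalently, $c$ is the boundary value of an odd meromorphic map on $\Delta$ whose only singularity is, at most, a simple pole at $0$.
\item A {\em real locus} is a smooth, compact, simply connected submanifold $\Sigma\subset Q$ of real dimension $n$ such that $\Sigma=-\Sigma$ and $T_x\Sigma\cap iT_x\Sigma=0$ for all $x\in\Sigma$.
\item A Finsler metric $F$ on a real locus $\Sigma$ is {\em polar} if there are polar loops $c_v$ in $\Sigma$, one for each $v\in S\Sigma$, such that $(v,t)\mapsto c_v(t)$ is smooth and
\[
\dot c_v(0)=v,\qquad \dot c_v(s)\in S\Sigma,\qquad c_{\dot c_v(s)}(t)=c_v(s+t).
\]
In this case we also say that $\Sigma$ is polar.
\end{enumerate}
\end{defi}

Condition (iii) does not mention geodesics or curvature. It asks for a family of polar loops, invariant under shifts of the parameter, whose velocities at each point form a strongly convex hypersurface around the origin. The round sphere $S^n\subset\R^{n+1}$ is polar, with $c_v(t)=x\cos t+v\sin t$ for $v\in S_xS^n$.

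For $x\in\Sigma$, put $\Lambda_x=\R x\oplus T_x\Sigma$. Any real basis of $\Lambda_x$ is a complex basis of $\C^{n+1}$. A vector $w\in\Lambda_x$ is tangent to $\Sigma$ if and only if $x\cdot w=0$.

\subsection{Curvature of a polar metric}
Fix a polar metric and a loop $c=c_v$. For $\eta\in T_vS\Sigma$, let $J_\eta(t)$ be the derivative of $c_v(t)$ with respect to $v$ in the direction $\eta$. Then $J_\eta$ is a polar loop tangent to $\Sigma$ along $c$, and it determines $\eta$.

\begin{lemma}\label{frame}
There is a smooth map $E:\bar\Delta\to GL(n+1,\C)$, even and holomorphic on $\Delta$, whose columns $e_0,\dots,e_n$ have the following properties on $\partial\Delta$.
\begin{enumerate}[(i)]
\item They form a real basis of $\Lambda_{c(t)}$.
\item $c\cdot e_0=\cos t$, $c\cdot e_n=\sin t$, and $c\cdot e_j=0$ for $1\le j\le n-1$.
\item The polar loops $J$ with $J(t)\in\Lambda_{c(t)}$ are exactly the loops $E(t)(a\cos t+b\sin t)$ with $a,b\in\R^{n+1}$.
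\end{enumerate}
\end{lemma}

\begin{proof}
Put $e_0=c\cos t-\dot c\sin t$ and $e_n=c\sin t+\dot c\cos t$. Then $e_0\pm ie_n=(c\pm i\dot c)e^{\pm it}$. The mode $-1$ is absent from $c-i\dot c$. So $e_0$ and $e_n$ contain only even non-negative modes.

Let $\eta_1,\dots,\eta_{n-1}$ be a basis of the tangent space of the indicatrix at $v$, regarded as vertical vectors. Then $J_{\eta_j}(0)=0$ and $\dot J_{\eta_j}(0)=\eta_j$. Write $J_{\eta_j}=\zeta^{-1}h_j(\zeta^2)$, with $h_j$ holomorphic on $\Delta$ and smooth on $\bar\Delta$. Since $h_j(1)=0$, the function
\[
e_j=\frac{J_{\eta_j}}{\sin t}=\frac{2i\,h_j(\zeta^2)}{\zeta^2-1}
\]
is even, holomorphic on $\Delta$ and smooth on $\bar\Delta$. On the circle it is tangent to $\Sigma$. So all the columns lie in $\Lambda_{c(t)}$, and (ii) holds. At $t=0$ the columns are $c(0),\eta_1,\dots,\eta_{n-1},v$, which form a basis.

It remains to see that $\det E$ has no zeros. The argument of the determinant of a real basis of $\Lambda_x$ is well defined modulo $\pi$. As $\Sigma$ is simply connected, it lifts to a smooth function $\mu:\Sigma\to\R$. Choose $h$ holomorphic on $\Delta$ and smooth on $\bar\Delta$, with ${\rm Im}\,h=\mu\circ c$ on the circle. Then $e^{-h}\det E$ is holomorphic on $\Delta$ and real on the circle, so it is constant. The constant is not zero, by the value at $t=0$. This proves the invertibility of $E$ and (i).

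If $J$ is as in (iii), then $E^{-1}J$ is both polar and real. So it contains only the modes $\pm1$. The converse is clear.
\end{proof}

\begin{thm}\label{curv}
If $F$ is a polar metric on $\Sigma$, then the loops $c_v$ are its geodesics and $(\Sigma,F)$ is a Zoll space form.
\end{thm}

\begin{proof}
Let $\psi_s(v)=\dot c_v(s)$. This is a flow on $S\Sigma$, and its generator $X'$ satisfies $\omega(X')=1$. For each $s$, the space
\[
\mathcal V_s=\{\eta\in T_vS\Sigma:J_\eta(s)=0\}
\]
is the preimage under $d\psi_s$ of the vertical space at $\dot c(s)$. So it has dimension $n-1$.

If $\eta\in\mathcal V_s$, part (iii) of Lemma \ref{frame} gives $J_\eta=\sin(t-s)E(t)a$ for some $a\in\R^{n+1}$. Since $c\cdot J_\eta=0$, part (ii) gives $a_0=a_n=0$. Counting dimensions,
\begin{equation}\label{Vs}
\{J_\eta:\eta\in\mathcal V_s\}=\sin(t-s)\cdot{\rm span}_\R\{e_1,\dots,e_{n-1}\}.
\end{equation}
For $\eta\in\mathcal V_s$, the vertical vector $d\psi_s(\eta)$ is $\dot J_\eta(s)$. Hence $e_1(s),\dots,e_{n-1}(s)$ span $\dot c(s)^\perp$.

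Now take $\eta\in\mathcal V_0\oplus\mathcal V_{\pi/2}$. By \eqref{Vs},
\[
\omega(d\psi_s\eta)=g_{\dot c(s)}(\dot c(s),J_\eta(s))=0\quad\text{for all }s.
\]
This space of vectors $\eta$ has dimension $2n-2$, so it equals $\ker\omega_v$, and $\psi_s$ preserves $\ker\omega$. As $\omega(X')=1$, the flow preserves $\omega$. Thus $X'$ is the Reeb field, and the loops $c_v$ are the geodesics.

Consequently, $e_j\sin t$ and $e_j\cos t$ are normal Jacobi fields for $1\le j\le n-1$. Putting $w=e_j''-e_j+Re_j$, their equations read
\[
w\sin t+2e_j'\cos t=0,\qquad w\cos t-2e_j'\sin t=0 .
\]
So $e_j'=0$ and $Re_j=e_j$. Hence $K=1$. Finally, all the loops are $2\pi$-periodic.
\end{proof}

\subsection{Stability of polar metrics}
The frame $E$ also solves the linearized boundary problem for polar loops, as usual in the perturbation theory of analytic discs (compare \cite{Gl,LeM07}).

\begin{thm}\label{open}
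Let $\Sigma$ be a polar real locus. Let $z:\Sigma\to Q$ be a smooth odd map which is sufficiently $C^6$-close to the inclusion. Then $z(\Sigma)$ is a polar real locus.
\end{thm}

\begin{proof}
Clearly $z$ is an embedding and $z(\Sigma)$ is a real locus. Let $\mathcal L$ be the Hilbert manifold of loops $(\gamma,r)$ in $\Sigma\times(0,\infty)$ of Sobolev class $H^3$ such that
\[
\gamma(t+\pi)=-\gamma(t),\qquad r(t+\pi)=r(t).
\]
Let $\mathcal H_-$ be the space of $H^3$ loops in $\C^{n+1}$ which contain only odd modes $\le-3$, and let $\Pi_-$ be the projection onto it. Define
\[
G_z(\gamma,r)=\Bigl(\Pi_-(r\,z\circ\gamma),\ \widehat{r^2}(0)-1,\ \widehat{r^2}(2)\Bigr)\in\mathcal H_-\times\R\times\C ,
\]
where the hats denote Fourier coefficients. This map is $C^2$ jointly in $(\gamma,r)\in\mathcal L$ and in the odd map $z\in C^6(\Sigma,\C^{n+1})$. For a fixed smooth $z$, it is smooth.

Suppose that $z$ takes values in $Q$ and $G_z(\gamma,r)=0$. Then $c=r\,z\circ\gamma$ contains only odd modes $\geq-1$. So the real function $r^2=c\cdot c$ contains only the modes $0,\pm2$, and the last two equations give $r=1$. Thus the zeros of $G_z$ are the loops $(\gamma,1)$ for which $z\circ\gamma$ contains only odd modes $\geq -1$. In particular, the zero set is invariant under shifts of $t$.

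Let $G$ be the map corresponding to the inclusion. We compute $dG$ at $(c_v,1)$. By Lemma \ref{frame}, a tangent vector can be written as
\[
\delta\gamma+\delta r\,c_v=Ej,\qquad \delta r=j_0\cos t+j_n\sin t ,
\]
where $j$ is any $H^3$ loop in $\R^{n+1}$ with odd modes only. The first component of $dG$ is $j\mapsto\Pi_-(Ej)$.

This component is onto. Indeed, given $w\in\mathcal H_-$, take $j=2\,{\rm Re}\,\Pi_-(E^{-1}w)$. Then $j-E^{-1}w$ has only modes $\geq-1$, and so has $Ej-w$. As in part (iii) of Lemma \ref{frame}, the kernel of this component consists of the loops $j=a\cos t+b\sin t$. On that kernel, $\delta r$ runs over the span of $1,\cos2t,\sin2t$. Therefore $dG$ is onto, and its kernel has dimension $(2n+2)-3=2n-1$.

This is the dimension of the compact submanifold $\mathcal S=\{(c_v,1):v\in S\Sigma\}$ of $\mathcal L$. So $dG$ is an isomorphism on each normal space of $\mathcal S$. Apply the implicit function theorem in a tubular neighborhood $\mathcal U$ of $\mathcal S$. For $z$ close to the inclusion, $\mathcal S_z=G_z^{-1}(0)\cap\mathcal U$ is a smooth compact submanifold, which tends to $\mathcal S$ in the $C^2$ topology as $z$ tends to the inclusion. Shifts preserve $\mathcal S$ and the $H^3$ distance, and $\mathcal U$ contains a uniform neighborhood of $\mathcal S$. So shifts preserve $\mathcal S_z$.

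The $2$-jet of $\gamma$ at $t=0$ is a smooth function on $\mathcal L$. In particular, $\gamma\mapsto\dot\gamma(0)$ embeds $\mathcal S_z$ in $T\Sigma$ as a smooth hypersurface $C^2$-close to $S\Sigma$. This hypersurface is therefore the unit bundle of a Finsler metric. The accelerations at $t=0$ define a smooth vector field on it. By shift invariance, the curves $\dot\gamma$ are the integral curves of this field. So $\gamma(t)$ is smooth in $(\dot\gamma(0),t)$, and the loops $z\circ\gamma$ satisfy Definition \ref{dpolar}.
\end{proof}

\section{The complex manifold of a Zoll space form}\label{s3}

Throughout this section, $(M,F)$ is an arbitrary Zoll space form. We identify $M$ with the zero section of $TM$.

\subsection{The complex structure}
By Lemma \ref{alpha}, the circle acts freely on $SM\times\Delta$ by $(v,\zeta)\mapsto(\phi_tv,e^{-it}\zeta)$. Let $Z^\circ$ be the quotient, and let $H=\{\zeta=0\}\subset Z^\circ$ be the space of geodesics. We identify $Z^\circ\setminus H$ with $TM\setminus M$ by
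\begin{equation}\label{ident}
[v,e^{it-s}]=s\,\dot\gamma_v(t),\qquad s>0 .
\end{equation}
Then $Z=TM\cup H$ is a smooth compact manifold of real dimension $2n$.

Let $\mathcal D$ be the complex distribution of rank $n+1$ on $SM\times\C$ spanned by
\begin{equation}\label{fields}
\partial_{\bar\zeta},\qquad T=X-i\zeta\partial_\zeta,\qquad W_e=(1+\zeta^2)\,e^\vv+i(\zeta^2-1)\,e^\hh .
\end{equation}
Here $e$ runs over a local frame of $v^\perp$ which does not depend on $\zeta$. Consider also the submersion
\[
\Phi:SM\times\partial\Delta\to M,\qquad\Phi(v,e^{it})=\gamma_v(t).
\]
On the unit circle, $W_e=2\zeta(\cos t\,e^\vv-\sin t\,e^\hh)$. Since $K=1$, this vector corresponds to a Jacobi field which vanishes at time $t$. Moreover, $T$ acts there as $X-\partial_t$ on functions holomorphic in $\zeta$. So we have:
\begin{equation}\label{kernel}
\text{\em on $|\zeta|=1$, the fields $T$ and $W_e$ span the complexified kernel of $d\Phi$.}
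\end{equation}

\begin{prop}\label{complex}
The space $Z$ is a compact complex manifold whose holomorphic charts are $C^1$, and smooth away from $M$. Over $Z^\circ$, its $(0,1)$-vectors are the projections of the vectors of $\mathcal D$. Moreover:
\begin{enumerate}[(i)]
\item $H$ is a smooth complex hypersurface, and the discs $\zeta\mapsto[v,\zeta]$ are holomorphic and transverse to $H$;
\item along $M$, the complex structure sends each vector tangent to $M$ to its vertical lift. In particular, $M$ is totally real.
\end{enumerate}
\end{prop}

\begin{proof}
The fields $T$ and $W_e$ have coefficients which are polynomial in $\zeta$, and they commute with $\partial_{\bar\zeta}$. The wedge product of any of their brackets with all of them is again polynomial in $\zeta$. It vanishes on the unit circle by \eqref{kernel}, and hence everywhere. So $\mathcal D$ is involutive.

The generator $T+i\bar\zeta\partial_{\bar\zeta}$ of the circle action lies in $\mathcal D$, so $\mathcal D$ is invariant. The vectors $W_e$ and $\bar W_e$ are independent when $|\zeta|\neq1$. Thus $\mathcal D+\bar{\mathcal D}$ is the whole complexified tangent bundle of $SM\times\Delta$, and $\mathcal D\cap\bar{\mathcal D}$ is spanned by the generator. So $\mathcal D$ defines an integrable complex structure $\I$ on $Z^\circ$, and (i) is read from \eqref{fields}.

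Now identify $Z^\circ\setminus H$ with $SM\times(0,\infty)$ by $\zeta=e^{-s}$. The $(0,1)$-vectors are spanned by $X+i\partial_s$ and $\cosh s\,e^\vv-i\sinh s\,e^\hh$. That is,
\begin{equation}\label{Iformula}
\I X=\partial_s,\qquad \I e^\hh=\coth s\;e^\vv .
\end{equation}
To express this on $TM$ at $y=sv$, use natural coordinates $(x,y)$ and the nonlinear connection $N$. Put
\[
w^H=w^j(\partial_{x^j}-N^k_j\partial_{y^k}),\qquad w^V=w^j\partial_{y^j}.
\]
Then $X=v^H$, $\partial_s=v^V$, $e^\hh=e^H$ and $e^\vv=s\,e^V$. Therefore
\[
\I w^H=(A_yw)^V,\qquad A_y={\rm Id}+(s\coth s-1)P_v ,
\]
where $P_v$ is the $g_v$-orthogonal projection onto $v^\perp$.

Away from $y=0$, both $N$ and $P_v$ are smooth. They are positively homogeneous in $y$, of degrees $1$ and $0$ respectively, and $s\coth s-1=O(s^2)$. So $\I$ extends across $M$ as a Lipschitz almost complex structure which satisfies (ii). Its Nijenhuis tensor vanishes almost everywhere. By the theorem of Hill and Taylor \cite{HT}, a Lipschitz almost complex structure with this property has local holomorphic coordinates of class $C^1$.
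\end{proof}

\subsection{Characterization of the quadric}
Let $u:TM\to[0,\infty)$ be the function $F$, so that $u=s=-\log|\zeta|$ away from $M$. Let $L$ be the holomorphic line bundle of the divisor $H$, and $\sigma$ its canonical section. By part (i) of Proposition \ref{complex}, a local defining function of $H$ is $\zeta$ times a smooth nonvanishing function. So $|\sigma|=|\zeta|$ defines a smooth Hermitian metric on $L$ over $Z^\circ$.

\begin{lemma}\label{ample}
The function $u$ is plurisubharmonic on $TM$, and $L$ is ample.
\end{lemma}

\begin{proof}
By \eqref{Iformula}, $d^cu:=-du\circ\I$ equals $-\omega$ on $SM\times(0,\infty)$. So $dd^cu=-d\omega$. For $Y=e^\hh+f^\vv+aX+b\,\partial_s$, formula \eqref{domega} gives
\begin{equation}\label{levi}
dd^cu(Y,\I Y)=\coth s\;g_v(e,e)+\tanh s\;g_v(f,f).
\end{equation}
Hence $u$ is plurisubharmonic on $TM\setminus M$, and $u^2$ is strictly plurisubharmonic there. As $u$ is continuous, non-negative and zero on $M$, it is plurisubharmonic on all of $TM$.

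Up to a positive factor, the curvature form of $L$ over $Z^\circ$ is the form induced by $-d\omega$. On $H$ we have $\I e^\hh=e^\vv$, so this form is positive on $H$. By Kodaira's theorem, $L|_H$ is ample.

We now use Grauert's criterion \cite[\S3]{Gr}: a line bundle on a compact complex manifold is ample if, for each irreducible analytic subset $Y$ of positive dimension, some positive power of its restriction to $Y$ has a section which vanishes somewhere but not identically. For $Y\subset H$ this holds because $L|_H$ is ample. For $Y\not\subset H$ we can take $\sigma$, provided that $Y$ meets $H$.

Suppose that $Y\subset TM$. Then $u$ is constant on $Y$, by the maximum principle. The constant cannot be positive, because $u^2$ is strictly plurisubharmonic away from $M$. It cannot be zero, because $M$ is totally real.
\end{proof}

\begin{lemma}\label{chern}
$c_1(Z)=n\,c_1(L)$.
\end{lemma}

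\begin{proof}
Orient $M$. At $v\in SM$, choose a positive $g_v$-orthonormal basis $v,b_1,\dots,b_{n-1}$. Define complex one-forms on $SM\times\Delta$ by $\theta^0=d\zeta+i\zeta\omega$ and
\[
\theta^j(e^\hh+f^\vv)=(1+\zeta^2)\,g_v(b_j,e)-i(\zeta^2-1)\,g_v(b_j,f),\qquad 1\le j\le n-1,
\]
where these last forms vanish on $X$, $\partial_\zeta$ and $\partial_{\bar\zeta}$. The $n$ forms are independent and annihilate $\mathcal D$. The product
\[
\Omega=\zeta^{-n}\,\theta^0\wedge\theta^1\wedge\dots\wedge\theta^{n-1}
\]
does not depend on the basis.

It is also invariant under the circle action. This is clear for $\theta^0/\zeta$. For $j\geq1$, write $\zeta=e^{i\tau}$ and let $J$ be the Jacobi field of $e^\hh+f^\vv$. Then $\theta^j/\zeta$ takes the value $2J_j(\tau)$ on this vector, where $J_j$ is the $j$-th component of $J$ in the parallel frame, continued analytically. The action replaces $J$ by $J(t+\cdot)$ and $\tau$ by $\tau-t$, so this value does not change.

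Thus $\Omega$ descends to an $(n,0)$-form on $Z^\circ\setminus H$. Moreover, $\sigma^n\Omega$ extends to a smooth nowhere vanishing section of $K_Z\otimes L^n$ over $Z^\circ$.

At $y=sv$, in oriented natural coordinates, the formulas in the proof of Proposition \ref{complex} give
\[
\Omega=2^{n-1}i\,\sqrt{\det g_v}\;\bigwedge_{k=1}^n(dx^k+i\,dy^k)+O(s)\qquad\text{as }s\to0 .
\]
Fix a Riemannian metric $g^0$ on $M$. Multiply $\Omega$ by a smooth positive function on $Z^\circ$ which equals $(\det g^0/\det g_v)^{1/2}$ for small $s$. The product extends continuously across $M$ without zeros. So $K_Z\otimes L^n$ is topologically trivial.
\end{proof}

\begin{thm}\label{quadric}
There is a biholomorphism $z=(z_0,\dots,z_n):TM\to Q$ such that:
\begin{enumerate}[(i)]
\item the holomorphic functions on $TM$ with at most a simple pole along $H$ are the affine functions of $z$;
\item $u=\log|z|+O(1)$;
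\item $z[v,-\zeta]=-z[v,\zeta]$.
\end{enumerate}
\end{thm}

\begin{proof}
Kobayashi and Ochiai \cite{KO} proved that a compact complex $n$-manifold with an ample line bundle $L$ such that $c_1(Z)=n\,c_1(L)$ is a quadric in $\CP^{n+1}$, with $L=\mathcal O(1)$. This applies by Lemmas \ref{ample} and \ref{chern}.

The hyperplane section $H=\{\sigma=0\}$ is smooth. So $\sigma$ can be completed to a basis $\sigma,\sigma_0,\dots,\sigma_n$ of the sections of $L$ in which the quadric has equation $\sum\sigma_j^2=\sigma^2$. Put $z_j=\sigma_j/\sigma$. Then (i) is clear, and (ii) follows from $|\sigma|=e^{-u}$ near $H$.

The involution $\iota[v,\zeta]=[v,-\zeta]$ preserves the distribution \eqref{fields}. It agrees with $d\alpha$ on $TM\setminus M$, so it extends to a holomorphic involution of $Z$. The poles of $z\circ\iota+z$ cancel on each disc. So this map is holomorphic on $Z$, and equals a constant $b$. Then $(b-z)\cdot(b-z)=1$ on $Q$. Since $Q$ lies in no affine hyperplane, $b=0$.
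\end{proof}

\subsection{Regularity and uniqueness}
So far, we only know that $z$ is $C^1$ along $M$. The following lemma improves this.

\begin{lemma}\label{smooth}
Let $f:M\to\C$ be continuous. Suppose that, for every $v\in SM$, the loop $f\circ\gamma_v$ contains only Fourier modes $\geq-1$. Then $f$ is smooth.
\end{lemma}

\begin{proof}
Take local coordinates $(t,q)$ on $SM$ in which $X=\partial_t$. Then
\[
f\circ p=\sum_{k\geq-1}f_k(q)e^{ikt},\qquad |f_k|\le\max|f| ,
\]
in the sense of distributions. Multiply by a product of cutoffs $\chi(t)\chi_1(q)$. The Fourier transform of the result at $(\tau,\eta)$ is bounded by a constant times $\sum_{k\geq-1}|\hat\chi(\tau-k)|$. This decreases rapidly as $\tau\to-\infty$, uniformly in $\eta$. So every covector in the wave front set of $f\circ p$ is non-negative on $X$.

Since $p$ is a submersion, the wave front set of $f\circ p$ is the pull-back of that of $f$ (see \cite[Ch.~8]{Ho}). Thus a covector $\xi$ in the wave front set of $f$ at $x$ satisfies $\xi(v)\geq0$ for every $v\in S_xM$. No nonzero covector has this property.
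\end{proof}

\begin{prop}\label{realize}
The restriction $z|_M$ is a smooth embedding, $z(M)$ is a real locus, and it carries $F$ as a polar metric.
\end{prop}

\begin{proof}
By \eqref{ident}, the map $\zeta\mapsto z[v,\zeta]$ extends continuously to the unit circle, with boundary value $z\circ\gamma_v$. By Theorem \ref{quadric}, it is odd and meromorphic, and its only singularity is a simple pole at $0$. So $z\circ\gamma_v$ contains only odd modes $\geq-1$, and $z|_M$ is smooth by Lemma \ref{smooth}.

As $z$ is a $C^1$ diffeomorphism, $z|_M$ is an embedding. Its image is totally real by Proposition \ref{complex}, and symmetric because $z\circ\alpha=-z$. The loops $z\circ\gamma_v$ satisfy Definition \ref{dpolar}.
\end{proof}

We will use a standard removal of singularities: a continuous function which is holomorphic outside a closed $C^1$ submanifold of real codimension at least two is holomorphic.

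\begin{prop}\label{unique}
Let $z':M\to Q$ be a smooth map such that all the loops $z'\circ\gamma_v$ are polar. Then $z'=Az|_M$ for some $A\in O(n+1,\C)$.
\end{prop}

\begin{proof}
Let $f$ be a component of $z'$, and let $\hat f(v,\cdot)$ be the meromorphic extension of $f\circ\gamma_v$ to the disc. Then $\zeta\hat f$ is smooth on $SM\times\bar\Delta$ and holomorphic in $\zeta$. On the unit circle $\hat f=f\circ\Phi$. So $T\hat f$ and $W_e\hat f$ vanish there, by \eqref{kernel}. Being meromorphic in $\zeta$, they vanish identically.

Thus $\hat f$ descends to a holomorphic function on $TM\setminus M$. It extends continuously to $M$, and hence holomorphically. It has at most a simple pole along $H$, and it is odd in $\zeta$. By Theorem \ref{quadric}, it is a linear function of $z$. So $z'=Az|_M$ for some matrix $A$.

The quadratic form $Az\cdot Az-z\cdot z$ vanishes on $z(M)$, which is totally real of dimension $n$. So it vanishes on $Q$, and by homogeneity on $\C^{n+1}$.
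\end{proof}

To recover the metric from the locus, define for any real locus $\Sigma$
\[
u_\Sigma=\sup\{w:\ w\text{ plurisubharmonic on }Q,\ \ w|_\Sigma\le0,\ \ w\le\log|z|+O(1)\}.
\]
This is the Siciak--Zaharjuta extremal function of $\Sigma$. The formula below is of the same kind as Baran's metric for compact subsets of $\R^n$ \cite{Ba}.

\begin{prop}\label{formula}
Let $F$ be a polar metric on $\Sigma$, and let $y\in T_x\Sigma$. For every $C^1$ curve $\beta$ in $Q$ with $\beta(0)=x$ and $\dot\beta(0)=iy$,
\begin{equation}\label{baran}
F(y)=\lim_{\varepsilon\to0^+}\frac{u_\Sigma(\beta(\varepsilon))}{\varepsilon}.
\end{equation}
In particular, a real locus carries at most one polar metric.
\end{prop}

\begin{proof}
By Theorem \ref{curv}, this section applies to $M=\Sigma$. By Proposition \ref{unique}, we can choose $z$ so that $z|_\Sigma$ is the inclusion. We use $z$ to identify $T\Sigma$ with $Q$.

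By Lemma \ref{ample} and Theorem \ref{quadric}, $u$ is one of the functions in the definition of $u_\Sigma$. Let $w$ be any other. Then $w[v,\zeta]+\log|\zeta|$ is subharmonic and bounded above on the punctured disc, and its upper limit on the unit circle is at most $0$. So $w[v,\zeta]\le-\log|\zeta|=u[v,\zeta]$. Hence $u_\Sigma=u$.

By part (ii) of Proposition \ref{complex}, the curve $\varepsilon\mapsto\varepsilon y$ in $T\Sigma$ has velocity $iy$ in $Q$. Along it, $u=\varepsilon F(y)$. Since $u$ is locally Lipschitz, the limit \eqref{baran} is the same for every curve with this velocity.
\end{proof}

\section{Classification and examples}\label{s4}

\subsection{General result and first consequences}
We denote by $F_\Sigma$ the polar metric of a polar real locus $\Sigma$.

\begin{thm}\label{main}
For every $n\geq2$, the assignment $\Sigma\mapsto(\Sigma,F_\Sigma)$ induces a bijection
\[
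\frac{\{\text{polar real loci in }Q\}}{O(n+1,\C)}\ \longrightarrow\ \frac{\{\text{Zoll space forms of dimension }n\}}{\text{isometries}} .
\]
Moreover:
\begin{enumerate}[(i)]
\item the unit speed geodesics of $F_\Sigma$ are polar loops, and $F_\Sigma$ is given by \eqref{baran};
\item the isometries from $(\Sigma,F_\Sigma)$ to $(\Sigma',F_{\Sigma'})$ are the restrictions of the matrices $A\in O(n+1,\C)$ such that $A\Sigma=\Sigma'$;
\item every real locus sufficiently close to a polar one, in the sense of Theorem \ref{open}, is polar.
\end{enumerate}
\end{thm}

\begin{proof}
The assignment is well defined, and (i) holds, by Theorem \ref{curv} and Proposition \ref{formula}. It is onto by Proposition \ref{realize}.

If $A\Sigma=\Sigma'$, then $A$ carries $F_\Sigma$ to a polar metric on $\Sigma'$, which must be $F_{\Sigma'}$. Conversely, an isometry $\Sigma\to\Sigma'$ sends geodesics to polar loops, and so does the inclusion of $\Sigma$. By Proposition \ref{unique}, these two maps into $Q$ differ by an element of $O(n+1,\C)$. This proves (ii) and the injectivity. Part (iii) is Theorem \ref{open}.
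\end{proof}

Near the round sphere the real loci are graphs. Call a smooth map $\xi:S^n\to\R^{n+1}$ an {\em odd vector field} if $x\cdot\xi(x)=0$ and $\xi(-x)=-\xi(x)$. Put
\[
\Sigma_\xi=\bigl\{\sqrt{1+|\xi(x)|^2}\;x+i\,\xi(x):\ x\in S^n\bigr\}\subset Q .
\]

\begin{cor}\label{fieldsmetrics}
Every odd vector field $\xi$ of sufficiently small $C^6$ norm determines a smooth, strongly convex Finsler metric $F_\xi$ on $S^n$ with constant flag curvature $1$. Two such metrics $F_\xi$ and $F_{\xi'}$ are isometric if and only if $A\Sigma_\xi=\Sigma_{\xi'}$ for some $A\in O(n+1,\C)$.
\end{cor}

\begin{proof}
Apply Theorem \ref{main} to the round sphere, and identify $\Sigma_\xi$ with $S^n$ by the given parametrization.
\end{proof}

So the moduli space contains an open subset of a Fr\'echet space, modulo the identifications made by a finite-dimensional group. The next result separates these metrics from the projectively flat ones.

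\begin{prop}\label{flat}
If $F_\Sigma$ is locally projectively flat, then $\Sigma$ is a real-analytic submanifold of $Q$.
\end{prop}

\begin{proof}
The charts in which the geodesics are straight differ by projective maps. As $\Sigma$ is compact and simply connected, they develop to a diffeomorphism $\delta:\Sigma\to S^n$ which sends geodesics to great circles. Fix $v$, and let $\vartheta(t)$ be the angle along the great circle $\delta\circ\gamma_v$.

Consider the space of variation fields of $\gamma_v$ through geodesics, modulo the fields tangent to $\gamma_v$. It can be written as $\R^2\otimes\R^{n-1}$ in two ways: with the functions $\cos t,\sin t$, using $F_\Sigma$, and with $\cos\vartheta,\sin\vartheta$, using the round metric. In both descriptions, the fields which vanish at a given time form a subspace $\ell\otimes\R^{n-1}$, where $\ell$ is a line. The cross-ratio operator of four such subspaces is the cross-ratio of the four lines. Hence $\tan\vartheta$ is a M\"obius function of $\tan t$. That is,
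\[
[\delta(\gamma_v(t))]=[a_v\cos t+b_v\sin t]\in\RP^n ,
\]
where $a_v,b_v\in\R^{n+1}$ are independent. The pair $(a_v,b_v)$ is unique up to a scalar, and can be chosen locally to depend smoothly on $v$.

Put $h(v,\zeta)=[(a_v+ib_v)+(a_v-ib_v)\zeta^2]\in\CP^n$. This map is holomorphic in $\zeta$, and equals $[\delta]\circ\Phi$ on the unit circle. As in Proposition \ref{unique}, it is annihilated by $\mathcal D$ and descends to a holomorphic map $h:Q\to\CP^n$. The restriction of $h$ to $\Sigma$ is a local diffeomorphism onto $\RP^n$. So $h$ is a local biholomorphism along $\Sigma$, and locally $\Sigma=h^{-1}(\RP^n)$.
\end{proof}

\begin{cor}\label{many}
For every $n\geq2$ and every $N$, there is an $N$-parameter family of pairwise non-isometric Finsler metrics on $S^n$ with constant flag curvature $1$ such that:
\begin{enumerate}[(i)]
\item their only isometries are the identity and the antipodal map;
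\item none of them is locally projectively flat.
\end{enumerate}
\end{cor}

\begin{proof}
We may assume that $N\geq n+1$. Fix a closed cap $B\subset S^n$ of radius less than $\pi/4$. Choose disjoint closed balls $B_1,\dots,B_N\subset B$ with different radii, whose centers span $\R^{n+1}$. Let $\xi_j$ be an odd vector field whose support is exactly $B_j\cup-B_j$. We consider the metrics $F_\xi$ with $\xi=\sum t_j\xi_j$, for small $t_j>0$.

Suppose that $A\Sigma_\xi=\Sigma_{\xi'}$ for two members of the family. The band $U=S^n\setminus(B\cup-B)$ is contained in both loci. It is connected and invariant under $-1$, and so is $AU$. The rest of $\Sigma_{\xi'}$ consists of two disjoint closed sets which are exchanged by $-1$. So $AU$ meets $U$ in a nonempty open set. Hence $A$ is real, and $A_*\xi=\xi'$.

Comparing supports, $AB_j=\pm B_j$ for each $j$. Comparing the maxima of $|\xi|$ and $|\xi'|$ on $B_j$ gives $t_j=t_j'$. The centers of the balls are eigenvectors of $A$, and no two of them are orthogonal. So $A=\pm{\rm Id}$. By Theorem \ref{main}, the metrics are pairwise non-isometric and satisfy (i).

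Finally, $\Sigma_\xi$ contains an open part of $S^n$ but is not contained in $\R^{n+1}$. So it is not analytic, and (ii) follows from Proposition \ref{flat}.
\end{proof}

\subsection{Classical cases and scope}

\begin{exe}\label{exBryant}
Let $A$ be a complex matrix close to the identity, and put $q(x,y)=Ax\cdot Ay$ and $q(x)=q(x,x)$. Consider the real locus
\[
\Sigma=\{Ax/\sqrt{q(x)}:\ x\in S^n\}.
\]
Each oriented real two-plane has a positive basis $a,b$ with $q(a+ib)=0$, which is unique up to rotation and scaling. For $x(t)=a\cos t+b\sin t$ we have $q(x(t))=\lambda+\mu\zeta^2$, with $|\mu|<|\lambda|$. So $Ax(t)/\sqrt{q(x(t))}$ is a polar loop. The geodesics are therefore the great circles. Solving $q(a+ib)=0$ for the length of $b$ modulo $a$ gives
\[
F(x,y)={\rm Re}\,\frac{\sqrt{q(x)q(y)-q(x,y)^2}-i\,q(x,y)}{q(x)} .
\]
These are Bryant's projectively flat metrics \cite{Br97,Br02}.
\end{exe}

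\begin{rem}
The rigidity theorem of \cite{Br06,KM} can be read off from Theorem \ref{main}. In a reversible space form, $\gamma_v(-\pi)=\gamma_{-v}(\pi)=\gamma_v(\pi)$, so the space form is Zoll. Both $c_v(t)$ and $c_v(-t)$ are then polar, which forces $c_v(t)=x\cos t+v\sin t$. Hence $\Sigma\subset\Lambda_x$ and $v\cdot v=1$ for all $v\in S\Sigma$. So the bilinear form is a Euclidean product on $\Lambda_x$, and $\Sigma$ is its round unit sphere.
\end{rem}

\begin{rem}\label{limits}
Two limitations should be noted.
\begin{enumerate}[(1)]
\item Polarity is an open condition, and it holds near $S^n$. We give no simpler test for it on a real locus far from the known ones.
\item Space forms which are not Zoll are not classified here. Many can be built from ours. If $\xi$ is invariant under a torus in $SO(n+1)$, that torus acts by isometries of $F_\xi$. The Zermelo deformations of $F_\xi$ by the corresponding small Killing fields again have $K=1$ \cite{FM}. For $\xi=0$ they are Katok's metrics. We do not claim that every space form arises in this way.
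\end{enumerate}
\end{rem}

\begin{thebibliography}{99}

\bibitem{AZ} H. Akbar-Zadeh, {\em Sur les espaces de Finsler \`a courbures sectionnelles constantes}, Acad. Roy. Belg. Bull. Cl. Sci. (5) 74 (1988), 281--322.

\bibitem{BCS} D. Bao, S.-S. Chern and Z. Shen, {\em An Introduction to Riemann--Finsler Geometry}, Graduate Texts in Mathematics 200, Springer, 2000.

\bibitem{BRS} D. Bao, C. Robles and Z. Shen, {\em Zermelo navigation on Riemannian manifolds}, J. Differential Geom. 66 (2004), 377--435.

\bibitem{Ba} M. Baran, {\em Bernstein type theorems for compact sets in $\R^n$}, J. Approx. Theory 69 (1992), 156--166.

\bibitem{Br97} R. L. Bryant, {\em Projectively flat Finsler 2-spheres of constant curvature}, Selecta Math. (N.S.) 3 (1997), 161--203.

\bibitem{Br02} R. L. Bryant, {\em Some remarks on Finsler manifolds with constant flag curvature}, Houston J. Math. 28 (2002), 221--262.

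\bibitem{Br06} R. L. Bryant, {\em Geodesically reversible Finsler 2-spheres of constant curvature}, in: Inspired by S. S. Chern, World Scientific, 2006, 95--111.

\bibitem{BFIMZ} R. L. Bryant, P. Foulon, S. Ivanov, V. S. Matveev and W. Ziller, {\em Geodesic behavior for Finsler metrics of constant positive flag curvature on $S^2$}, J. Differential Geom. 117 (2021), 1--22.

\bibitem{BL} D. Burns and K. K. Leung, {\em The complex Monge--Amp\`ere equation, Zoll metrics and algebraization}, Math. Ann. 371 (2018), 1--40.

\bibitem{DK} T. Duchamp and M. Kalka, {\em Singular Monge--Amp\`ere foliations}, Math. Ann. 325 (2003), 187--209.

\bibitem{FM} P. Foulon and V. S. Matveev, {\em Zermelo deformation of Finsler metrics by Killing vector fields}, Electron. Res. Announc. Math. Sci. 25 (2018), 1--7.

\bibitem{Gl} J. Globevnik, {\em Perturbation by analytic discs along maximal real submanifolds of $\C^N$}, Math. Z. 217 (1994), 287--316.

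\bibitem{Gr} H. Grauert, {\em \"Uber Modifikationen und exzeptionelle analytische Mengen}, Math. Ann. 146 (1962), 331--368.

\bibitem{GS} V. Guillemin and M. Stenzel, {\em Grauert tubes and the homogeneous Monge--Amp\`ere equation}, J. Differential Geom. 34 (1991), 561--570.

\bibitem{HT} C. D. Hill and M. Taylor, {\em Integrability of rough almost complex structures}, J. Geom. Anal. 13 (2003), 163--172.

\bibitem{Ho} L. H\"ormander, {\em The Analysis of Linear Partial Differential Operators I}, 2nd ed., Springer, 1990.

\bibitem{JS} M. A. Javaloyes and M. S\'anchez, {\em On the definition and examples of Finsler metrics}, Ann. Sc. Norm. Super. Pisa Cl. Sci. (5) 13 (2014), 813--858.

\bibitem{KM} C.-W. Kim and K. Min, {\em Finsler metrics with positive constant flag curvature}, Arch. Math. (Basel) 92 (2009), 70--79.

\bibitem{KO} S. Kobayashi and T. Ochiai, {\em Characterizations of complex projective spaces and hyperquadrics}, J. Math. Kyoto Univ. 13 (1973), 31--47.

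\bibitem{LM} C. Lange and T. Mettler, {\em Deformations of the Veronese embedding and Finsler 2-spheres of constant curvature}, J. Inst. Math. Jussieu 21 (2022), 2103--2134.

\bibitem{LeM02} C. LeBrun and L. J. Mason, {\em Zoll manifolds and complex surfaces}, J. Differential Geom. 61 (2002), 453--535.

\bibitem{LeM07} C. LeBrun and L. J. Mason, {\em Nonlinear gravitons, null geodesics, and holomorphic disks}, Duke Math. J. 136 (2007), 205--273.

\bibitem{LeM10} C. LeBrun and L. J. Mason, {\em Zoll metrics, branched covers, and holomorphic disks}, Comm. Anal. Geom. 18 (2010), 475--502.

\bibitem{LS} L. Lempert and R. Sz\H{o}ke, {\em Global solutions of the homogeneous complex Monge--Amp\`ere equation and complex structures on the tangent bundle of Riemannian manifolds}, Math. Ann. 290 (1991), 689--712.

\bibitem{Me} T. Mettler, {\em Reduction of $\beta$-integrable 2-Segre structures}, Comm. Anal. Geom. 21 (2013), 331--353.

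\bibitem{Sh96} Z. Shen, {\em Finsler manifolds of constant positive curvature}, in: Finsler Geometry, Contemp. Math. 196, Amer. Math. Soc., 1996, 83--93.

\bibitem{Sh01} Z. Shen, {\em Lectures on Finsler Geometry}, World Scientific, 2001.

\bibitem{Sh03} Z. Shen, {\em Projectively flat Finsler metrics of constant flag curvature}, Trans. Amer. Math. Soc. 355 (2003), 1713--1728.

\end{thebibliography}

\end{document}
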